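# KÄHLER COHOMOLOGY PROJECTIVE SPACES AND UNIQUENESS THEOREMS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove 2-adic congruences for the first Chern class of a compact Kähler manifold with the integral cohomology ring of $\mathbf{C}P^n$. They imply that such a manifold is biholomorphic to $\mathbf{C}P^n$ for infinitely many $n$, including all $n=2^k+1$. This answers a question of Debarre, and proves a conjecture of Fujita, in these dimensions. Neither had been settled in any dimension above six. Fujita's conjecture, which concerns Fano manifolds, is also proved in dimension seven and in infinitely many even dimensions.

## 1. INTRODUCTION

Let $X$ be a compact Kähler manifold of complex dimension $n$. We call $X$ a *Kähler cohomology* $\mathbf{C}P^n$ if there is an isomorphism of graded rings

$$(1.1)\qquad H^*(X,\mathbf Z)\cong \mathbf Z[x]/(x^{n+1}),\qquad \deg x=2.$$

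By the theorem of Hirzebruch-Kodaira [6] and Yau [15], $X$ is biholomorphic to $\mathbf{C}P^n$ if it is homeomorphic to $\mathbf{C}P^n$. The proof needs the rational Pontryagin classes of $X$ to be the standard ones (cf. [11]). These classes are determined neither by (1.1) nor by the homotopy type.

In 1980 Fujita [4] conjectured that a Fano manifold satisfying (1.1) is $\mathbf{C}P^n$, and he proved this for $n\le5$. Lanteri and Struppa [10] removed the Fano assumption for $n=3$. Libgober and Wood [13] showed that a compact Kähler manifold homotopy equivalent to $\mathbf{C}P^n$ is $\mathbf{C}P^n$ when $n\le 6$.

Debarre [2] asked whether *every* Kähler cohomology $\mathbf{C}P^n$ is $\mathbf{C}P^n$. He showed that this is so for $n\le6$, apart from possible ball quotients for $n=4,6$. For $n=7$ he reduced the question to the four cases $c_1(X)=\pm2x,\pm4x$. These arguments solve Diophantine equations in the Chern classes, one dimension at a time. To our knowledge no dimension $n\ge7$ has been settled, even for Fano manifolds or under homotopy equivalence; see the survey in [14, Section 2]. Fujita's related conjectures on compactifications of homology cells assume in addition a smooth divisor with the cohomology of a hyperplane. For those we refer to [12].

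We obtain two kinds of uniqueness results.

With no assumption on the sign of $c_1$ or on the fundamental group, we answer Debarre's question affirmatively for $n=9,17,33,65,\dots$. The answer is also affirmative for $n=2^k\mu+1$, with $\mu$ any fixed odd number and $k$ large. Altogether the method covers at least a constant times $N/(\log N)^{2+\varepsilon}$ dimensions $n\le N$.

For Fano manifolds we also cover $n=7,13,25,49,\dots$ and $n=18,34,66,\dots$. We do not settle either problem for all $n$.

Both results come from the expansion of the $\chi_y$-genus at $y=1$. We write the coefficients as residues in the variable $\tanh(x/2)$. The integrands turn out to be integral power series in $\cosh x-1$, and this makes the residues 2-adically continuous functions of the dimension. When $n$ is 2-adically close to $1$ or $2$, they determine $c_1$ (up to sign in the second case) modulo a high power of $2$. The substitution is the classical one of Hirzebruch [5]. A 2-adic study of the signature formula was made earlier by Kitada and Nagura [8], who showed that $p_1$ of a homotopy $\mathbf{C}P^{2k}$ is standard modulo $16$.

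Section 2 collects the known facts that we use. The congruences are established in Section 3. The uniqueness theorems are stated and proved in Section 4.

## 2. PRELIMINARIES

**2.1. The $\chi_y$-genus.** Let $X$ be a projective manifold of dimension $n$, with formal Chern roots $x_1,\dots,x_n$. The Hirzebruch-Riemann-Roch theorem [5] gives

$$\chi_y(X)=\sum_p\chi(X,\Omega^p_X)y^p=\int_X\prod_{i=1}^n\frac{x_i(1+ye^{-x_i})}{1-e^{-x_i}}.$$

Put

$$a(x)=\frac{x/2}{\sinh(x/2)},\qquad \widehat A(X)=\prod_i a(x_i),\qquad \mathcal L(X)=\prod_i\frac{x_i/2}{\tanh(x_i/2)}.$$

Then $\mathrm{td}(X)=e^{c_1(X)/2}\widehat A(X)$. Since $\cosh(x/2)=a(x)/a(2x)$, we also have

$$(2.1)\qquad \mathcal L(X)=\prod_i\frac{a(x_i)^2}{a(2x_i)}.$$

With $e_r$ the $r$-th elementary symmetric function, define

$$(2.2)\qquad I_r(X)=2^n\int_X\mathcal L(X)\,e_r\Big(\tanh\frac{x_1}2,\dots,\tanh\frac{x_n}2\Big).$$

The identity

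$$\frac{x(1+ye^{-x})}{1-e^{-x}}=\frac{x/2}{\tanh(x/2)}\Big((1+y)+(1-y)\tanh\frac x2\Big)$$

shows that

$$(2.3)\qquad 2^n\chi_y(X)=\sum_{r=0}^nI_r(X)(1+y)^{n-r}(1-y)^r.$$

**2.2. Kähler cohomology projective spaces.** From now on $X$ is a Kähler cohomology $\mathbf{C}P^n$. By the Hodge decomposition it has the Hodge numbers of $\mathbf{C}P^n$. Hence it is projective, and we may take $x=c_1(L)$ with $L$ ample. Then $\int_Xx^n=1$. Define integers $c_k$ and $\sigma_k$, for $1\le k\le n$, by

$$c_k(X)=c_kx^k,\qquad \sum_ix_i^k=\sigma_kx^k.$$

We have $\chi_y(X)=(1-(-y)^{n+1})/(1+y)$. Substitute $2=(1+y)+(1-y)$ and $-2y=(1-y)-(1+y)$, and compare with (2.3). This gives

$$(2.4)\qquad I_r(X)=\binom{n+1}r\qquad\text{if } n-r \text{ is even}.$$

Libgober and Wood [13] proved that the Chern number $c_1c_{n-1}$ is determined by $\chi_y$. Therefore

$$(2.5)\qquad c_1c_{n-1}=\tfrac12n(n+1)^2.$$

The theorem of Kobayashi and Ochiai [9] says that

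$$(2.6)\qquad c_1\le n+1,\quad\text{with equality only if } X\cong\mathbf{C}P^n.$$

Two more facts are needed only in dimension seven. The first is the nonnegativity of Fujita's $\Delta$-genus [3]:

$$(2.7)\qquad h^0(X,L)\le n+\int_Xx^n=n+1.$$

The second comes from comparing the coefficients of $(y+1)^4$ in $\chi_y(X)$ and $\chi_y(\mathbf{C}P^7)$. It is recorded in the section on sevenfolds of [2]:

$$(2.8)\qquad (c_1^2+3c_2)c_5-(c_1^3-3c_1c_2+3c_3)c_4=7728\qquad(n=7).$$

## 3. CONGRUENCES FOR THE FIRST CHERN CLASS

We use the variables

$$(3.1)\qquad s=\tanh\frac x2,\qquad z=\cosh x-1=\frac{2s^2}{1-s^2},\qquad \omega=2z=e^x+e^{-x}-2.$$

The first lemma is a standard integrality statement in the manner of Atiyah and Hirzebruch [1].

**Lemma 3.1.** *One has $c_1\equiv n+1 \pmod 2$. There are integers $A_0,\dots,A_n$ and a polynomial*

$$\Psi(\omega)=1+u\omega+v\omega^2+w\omega^3+\cdots\in\mathbf Z[\omega]$$

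*such that, in $\mathbf Q[x]/(x^{n+1})$,*

$$(3.2)\qquad \mathrm{ch}(TX)=\sum_jA_je^{jx},\qquad \widehat A(X)=a(x)^{n+1}\Psi(\omega).$$

*Proof.* Identify both $H^*(X,\mathbf Q)$ and $H^*(\mathbf{C}P^n,\mathbf Q)$ with $\mathbf Q[x]/(x^{n+1})$. The subring $R=\mathbf Z[e^{x},e^{-x}]$ has the $\mathbf Z$-basis $e^{jx}$, $0\le j\le n$, and also the $\mathbf Z$-basis $(1-e^{-x})^j$, $0\le j\le n$.

The number $\int\mathrm{td}(\mathbf{C}P^n)(1-e^{-x})^j$ is $1$ for $j\le n$ and $0$ for $j>n$. So the pairing $\int\mathrm{td}(\mathbf{C}P^n)\varphi\varphi'$ is unimodular on $R$. Consequently a rational class lies in $R$ as soon as it pairs integrally with every $e^{kx}$.

Let $\Phi=\mathrm{td}(X)/\mathrm{td}(\mathbf{C}P^n)$. Since $\chi(X,L^k)$ and $\chi(X,TX\otimes L^k)$ are integers, $\Phi$ and $\Phi\,\mathrm{ch}(TX)$ lie in $R$. As $\Phi$ has constant term $1$, it is a unit of $R$. Hence $\mathrm{ch}(TX)\in R$.

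Next,

$$\Phi=e^{(c_1-n-1)x/2}\,\widehat A(X)/a(x)^{n+1}.$$

The coefficient of $x$ in an element of $R$ is an integer, so $c_1-n-1$ is even. Thus $\widehat A(X)/a(x)^{n+1}$ lies in $R$, and it is even in $x$. The lowest term of an even element of $R$ is $\gamma x^{2i}$ with $\gamma\in\mathbf Z$. Subtracting $\gamma\omega^i$ and repeating, we obtain $\Psi$. Q.E.D.

By (3.2), $\sigma_k=\sum_jA_jj^k$ for $1\le k\le n$. In particular $c_1=\sum_j jA_j$.

**Lemma 3.2.** *Let $n\ge6$. Then*

$$(3.3)\qquad\begin{aligned}
\sigma_2&=n+1-24u,\\
\sigma_4&=n+1+240u-1440u^2+2880v,\\
\sigma_6&=n+1-504u+15120u^2-60480u^3-30240v-181440(w-uv).
\end{aligned}$$

*Moreover, the integer $B=\sum_{j\equiv2\ (\mathrm{mod}\ 4)}A_j$ is divisible by $4$.*

*Proof.* Take the logarithm of the second identity in (3.2), and use

$$\log a(x)=-\frac{x^2}{24}+\frac{x^4}{2880}-\frac{x^6}{181440}+\cdots,\qquad \omega=x^2+\frac{x^4}{12}+\frac{x^6}{360}+\cdots,$$

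$$\log\Psi=u\omega+\Big(v-\frac{u^2}2\Big)\omega^2+\Big(w-uv+\frac{u^3}3\Big)\omega^3+\cdots.$$

This gives (3.3).

Define integers $b_i$ by the identity of Laurent polynomials

$$\sum_jA_j(\xi^j+\xi^{-j}-2)=\sum_{i\ge1}b_i(\xi+\xi^{-1}-2)^i.$$

Putting $\xi=e^x$ gives $\sigma_2=b_1$, $\sigma_4=b_1+12b_2$ and $\sigma_6=b_1+60b_2+360b_3$. By (3.3),

$$b_2=22u-120u^2+240v,\qquad b_3=-5u+62u^2-168u^3-124v-504(w-uv).$$

Now take the value of the identity at $\xi=-1$ and subtract twice its value at $\xi=\sqrt{-1}$. The result is

$$8B=\sum_ib_i\big((-4)^i-2(-2)^i\big).$$

Hence $B\equiv b_2-6b_3\equiv2u+2u\equiv0\pmod4$. Q.E.D.

Define the power series

$$G=\frac{\Psi(\omega)^2}{\Psi(\omega^2+4\omega)},\qquad f_j=\frac{\tanh(jx/2)}{\tanh(x/2)},\qquad H=\sum_jA_jf_j.$$

They are even in $x$, so they are power series in $z$. Their constant terms are $1$, $j$ and $c_1$ respectively.

**Lemma 3.3.** *The series $G$ and $f_j$ lie in $\mathbf Z[[z]]$. Modulo $4\mathbf Z[[z]]$ one has $G\equiv1$ and*

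$$(3.4)\qquad f_j\equiv\begin{cases}
j, & j\text{ odd},\\[2pt]
i\Big(1+\dfrac1{1+z}\Big), & j=2i,\ i\text{ odd},\\[6pt]
i(z+z^2), & j=2i,\ i\text{ even}.
\end{cases}$$

*Proof.* In $\mathbf Z[\omega]$ we have $\Psi(\omega)^2\equiv\Psi(\omega^2)\equiv\Psi(\omega^2+4\omega)\pmod 2$. Therefore

$$G\in1+2\omega\mathbf Z[[\omega]]\subset1+4z\mathbf Z[[z]].$$

Every integral Laurent polynomial in $e^x$ that is even in $x$ lies in $\mathbf Z[\omega]$. For odd $j$ this applies to $\sinh(jx/2)/\sinh(x/2)$ and to $\cosh(jx/2)/\cosh(x/2)$. The latter has constant term $1$. So

$$f_j=j-\frac{j^3-j}{12}\,\omega+\cdots\in\mathbf Z[[\omega]].$$

Since $24$ divides $j^3-j$ and $\omega=2z$, the first case follows.

For $j=2i$ we have $f_j=(2+z)U/C$, where $U=\sinh(ix)/\sinh x$ and $C=\cosh(ix)$. Both $U$ and $2C$ lie in $\mathbf Z[\omega]$, and

$$U=i+\frac{i^3-i}6\,\omega+\cdots,\qquad 2C=2+i^2\omega+\frac{i^2(i^2-1)}{12}\,\omega^2+\cdots.$$

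Thus $C\in1+z\mathbf Z[z]$, and $f_j\in\mathbf Z[[z]]$. If $i$ is odd, then $U\equiv i$ and $C\equiv1+z$ modulo $4$. If $i$ is even, then $U\equiv i(1+z)$ modulo $4$ and $C\equiv1$ modulo $2$. This gives the other two cases. Q.E.D.

Let $M$ be a positive integer, and let $Q$ be the largest power of $2$ dividing $M$. For a power series $F$ in $z$, set

$$\lambda_M(F)=\mathop{\mathrm{Res}}_{s=0}\frac{F\,ds}{s^{2M+1}(1-s^2)},\qquad \delta_M(F)=\lambda_M(F)-F(0).$$

**Lemma 3.4.** *The functional $\delta_M$ vanishes on constants and maps $\mathbf Z[[z]]$ into $2Q\mathbf Z$. If $M$ is even, then $\delta_M(f_j)\equiv0\pmod{8Q}$ for every $j$.*

*Proof.* By (3.1), $\lambda_M(z^i)$ is the coefficient of $s^{2M}$ in $2^is^{2i}(1-s^2)^{-i-1}$. So

$$(3.5)\qquad \lambda_M(z^i)=2^i\binom Mi.$$

For $i\ge1$ this equals $\frac{2^iM}{i}\binom{M-1}{i-1}$. It is divisible by $2Q$, because $2^i$ does not divide $i$. This proves the first assertion. In particular, $\delta_M(F)$ modulo $8Q$ depends only on $F$ modulo $4$.

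If $M$ is even, (3.5) gives

$$\delta_M\Big(\frac1{1+z}\Big)=(1-2)^M-1=0,\qquad \delta_M(z+z^2)=2M^2.$$

For even $i$ the number $2iM^2$ is divisible by $8Q$. The second assertion now follows from (3.4). Q.E.D.

Write $v_2$ for the 2-adic valuation.

**Theorem 3.1.** *Let $X$ be a Kähler cohomology $\mathbf{C}P^n$.*

*(i) If $n\geq7$ is odd, then $c_1\equiv n+1\pmod4$.*

*(ii) If $n\ge5$ and $n\equiv1\pmod4$, then $c_1\equiv n+1\pmod{2^{v_2(n-1)+2}}$.*

*(iii) If $n\ge6$ and $n\equiv2\pmod4$, then $c_1\equiv\pm(n+1)\pmod{2^{v_2(n-2)+1}}$.*

*Proof.* Replacing $x$ by $2x$ turns $\omega$ into $\omega^2+4\omega$. So (2.1) and (3.2) give, modulo $x^{n+1}$,

$$\mathcal L(X)=\Big(\frac{x}{2s}\Big)^{n+1}G,\qquad \sum_i\tanh\frac{x_i}2=sH,\qquad \sum_i\tanh^2\frac{x_i}2=s^2\sum_jA_jf_j^2.$$

Integration over $X$ takes the coefficient of $x^n$, and $dx=2\,ds/(1-s^2)$. Hence, for any power series $F$ in $x$,

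$$(3.6)\qquad 2^n\int_X\mathcal L(X)F=\mathop{\mathrm{Res}}_{s=0}\frac{GF\,ds}{s^{n+1}(1-s^2)}.$$

We also note that if $n\ge6$, then $H$ is congruent to a constant modulo $2$. This follows from (3.4), because $B$ is even.

Suppose first that $n=2M+1$. By (2.4) and (3.6),

$$(3.7)\qquad n+1=I_1(X)=\lambda_M(GH)=c_1+\delta_M(GH).$$

If $n\ge7$, then $GH$ is constant modulo $2$. So $4$ divides $\delta_M(GH)$, which proves (i). If $M$ is even, Lemmas 3.3 and 3.4 give

$$\delta_M(GH)\equiv\sum_jA_j\delta_M(f_j)\equiv0\pmod{8Q}.$$

Since $8Q=2^{v_2(n-1)+2}$, this proves (ii).

Now suppose that $n=2M+2\ge6$ with $M$ even. We have $G=1-4uz+\cdots$ and $s^2=z/(2+z)$. So $F_0=(G-1)/s^2$ lies in $4\mathbf Z[[z]]$ and has constant term $-8u$. By (3.6), the equation $I_0(X)=1$ says that $\lambda_M(F_0)=0$. Lemma 3.4 then gives $8u\equiv0\pmod{8Q}$. By (3.3),

$$(3.8)\qquad \sigma_2\equiv n+1\pmod{8Q}.$$

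Next let $F_2=G\big(H^2-\sum_jA_jf_j^2\big)$, whose constant term is $c_1^2-\sigma_2$. By (2.4) and (3.6),

$$\lambda_M(F_2)=2I_2(X)=n(n+1).$$

The square of a series modulo $4$ depends only on the series modulo $2$. So $H^2$ is constant modulo $4$, and

$$\sum_jA_jf_j^2\equiv\sum_{j\text{ odd}}A_j+B\Big(1+\frac1{1+z}\Big)^2\pmod 4.$$

As $4$ divides $B$, the series $F_2$ is constant modulo $4$. Therefore $c_1^2-\sigma_2\equiv n(n+1)\pmod{8Q}$. With (3.8) this gives

$$c_1^2\equiv(n+1)^2\pmod{8Q}.$$

Both $c_1$ and $n+1$ are odd, so one of $c_1\pm(n+1)$ is twice an odd number. The other is then divisible by $4Q=2^{v_2(n-2)+1}$. This proves (iii). Q.E.D.

**Remark 3.1.** For even $n$, replacing each $c_k$ by $(-1)^kc_k$ preserves all Chern numbers and all the integrality used above. This accounts for the sign in (iii), and for the Fano assumption in our even dimensional results.

## 4. UNIQUENESS THEOREMS

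**4.1. Statements.** Our main result is the following.

**Theorem 4.1.** *Every Kähler cohomology $\mathbf{C}P^n$ is biholomorphic to $\mathbf{C}P^n$ in each of the following cases:*

*(i) $n=2^k+1$ with $k\ge3$;*

*(ii) $n=2^k\mu+1$ with $\mu$ odd and $2^k\ge100\mu^6$.*

*Moreover, for each $\varepsilon>0$ there is $C>0$ such that, for all large $N$, the same conclusion holds in at least $CN/(\log N)^{2+\varepsilon}$ dimensions $n\le N$.*

Together with the known cases $n=3,5$, this extends the theorem of Libgober and Wood.

**Corollary 4.1.** *For every $k\ge1$, a compact Kähler manifold homotopy equivalent to $\mathbf{C}P^{2^k+1}$ is biholomorphic to $\mathbf{C}P^{2^k+1}$.*

Fujita's conjecture holds in the dimensions of Theorem 4.1, and also in the following ones.

**Theorem 4.2.** *Let $n=3\cdot2^k+1$ with $k\ge1$, or $n=2^k+2$ with $k\ge4$. Then every Fano manifold with the integral cohomology ring of $\mathbf{C}P^n$ is biholomorphic to $\mathbf{C}P^n$.*

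**Remark 4.1.** For $n=7$, Theorems 3.1(i) and 4.2 remove three of the four cases left in [2]. The case $c_1=-4$, of general type, remains open.

**4.2. A numerical criterion.** Let $n=2M+1$ with $M>0$ even. Write $M=\mu Q$, with $\mu$ odd and $Q$ a power of $2$, and put $m=M+1$. Call an integer $d$, of either sign, *exceptional for $n$* if

$$(4.1)\qquad d\mid nm^2,\qquad d<m,\qquad d\equiv m\pmod{4Q}.$$

Such a $d$ satisfies $d\equiv1\pmod Q$. Also $d\ne1$, because $m\not\equiv1\pmod{2Q}$.

**Proposition 4.1.** *For such $n$, if a Kähler cohomology $\mathbf{C}P^n$ is not biholomorphic to $\mathbf{C}P^n$, then $c_1/2$ is exceptional for $n$.*

*Proof.* By Theorem 3.1(ii), $d=c_1/2$ is an integer congruent to $m$ modulo $4Q$. By (2.5), $dc_{n-1}=nm^2$. By (2.6), $d<m$. Q.E.D.

**Proposition 4.2.** *There is no exceptional integer if $Q\ge50\mu^6$, or if $\mu=1$ and $Q\ge8$.*

*Proof.* Suppose that $d$ is exceptional.

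If $d>0$, then $d=\alpha Q+1$ with $0<\alpha<\mu$. This is impossible for $\mu=1$. In general $\alpha Q\equiv-1\pmod d$, so

$$0\equiv\alpha^3nm^2\equiv(\alpha-2\mu)(\alpha-\mu)^2\pmod d.$$

The right side is nonzero. Hence $Q<d<2\mu^3$, contrary to the hypothesis.

Let $d<0$. Both $d$ and $nm^2/d$ are congruent to $1$ modulo $Q$. So there are integers $1\le\alpha\le\beta$ with

$$(\alpha Q-1)(\beta Q-1)=nm^2=2\mu^3Q^3+5\mu^2Q^2+4\mu Q+1.$$

Equivalently, for some integer $l\ge1$,

$$(4.2)\qquad \alpha+\beta+4\mu=lQ,\qquad \alpha\beta=2\mu^3Q+5\mu^2+l.$$

From $\alpha\beta\ge\alpha+\beta-1$ we get

$$(4.3)\qquad l\le2\mu^3+\frac{12\mu^3}{Q-1}.$$

Eliminating $Q$ from (4.2) gives

$$(4.4)\qquad (l\alpha-2\mu^3)(l\beta-2\mu^3)=P,\qquad P=l^3+5\mu^2l^2+8\mu^4l+4\mu^6.$$

Assume $Q\ge50\mu^6$. Then $l\le2\mu^3$ by (4.3), and $l\beta\le P+2\mu^3$ by (4.4). Therefore

$$Q\le\frac{2\beta+4\mu}l\le2\big(l+5\mu^2+8\mu^4+4\mu^6+2\mu^3\big)+4\mu\le46\mu^6,$$

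a contradiction.

Assume $\mu=1$ and $Q\ge8$. Then $l\le3$ by (4.3). The solutions of (4.4), with the resulting values of $Q=(\alpha+\beta+4)/l$, are as follows.

| $l$ | $P$ | $(\alpha,\beta)$ | $Q$ |
|---|---|---|---|
| $1$ | $18$ | $(3,20),\ (4,11),\ (5,8)$ | $27,\ 19,\ 17$ |
| $2$ | $48$ | $(2,13),\ (3,7),\ (4,5)$ | $19/2,\ 7,\ 13/2$ |
| $3$ | $100$ | $(1,34),\ (2,9),\ (4,4)$ | $13,\ 5,\ 4$ |

None of these values is a power of $2$ that is at least $8$. Q.E.D.

**4.3. Primes in arithmetic progressions.** For the counting statement we need two classical theorems (see [7]). Let $\pi(Y;q,b)$ be the number of primes $p\le Y$ with $p\equiv b\pmod q$, where $b$ is prime to $q$. Let $\varphi$ be Euler's function.

**Lemma 4.1.** *(i) (Siegel-Walfisz) For fixed $K>0$, one has $\pi(Y;q,b)\sim Y/(\varphi(q)\log Y)$ as $Y\to\infty$, uniformly for $q\le(\log Y)^K$.*

*(ii) (Brun-Titchmarsh) For $q<Y$, one has $\pi(Y;q,b)\le2Y/(\varphi(q)\log(Y/q))$.*

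**4.4. Proof of Theorem 4.1.** If $n=2^k\mu+1$, then $Q=2^{k-1}$. So Propositions 4.1 and 4.2 prove (ii), and they prove (i) for $k\ge4$. Two statements remain.

4.4.1. *Dimension nine.* Suppose $n=9$ and $X\not\cong\mathbf{C}P^9$. The only divisors of $225$ congruent to $5$ modulo $16$ are $5$ and $-75$. By Proposition 4.1 and (2.5),

$$c_1=-150,\qquad c_8=-3.$$

By (3.2) the total Chern class of $X$ is $\prod_j(1+jx)^{A_j}$. Let $\alpha$ and $\beta$ be the sums of the $A_j$ over $j\equiv1$ and over $j\equiv2\pmod3$ respectively. Then

$$c(X)\equiv(1+x)^\alpha(1-x)^\beta\pmod3.$$

In particular $\alpha-\beta\equiv c_1\equiv0\pmod3$. Modulo $9$, the number $j^6$ is $0$ if $3\mid j$ and $1$ otherwise. So (3.3) gives $\alpha+\beta\equiv\sigma_6\equiv1\pmod9$.

It follows that $\alpha=3\alpha'+2$ and $\beta=3\beta'+2$ with $\alpha'+\beta'\equiv2\pmod3$. Thus

$$c(X)\equiv(1+x^2+x^4)(1+x^3)^{\alpha'}(1-x^3)^{\beta'}\pmod3.$$

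Taking the coefficient of $x^8$, we find

$$2c_8\equiv(\alpha'-\beta')^2-(\alpha'+\beta')\equiv(\alpha'-\beta')^2-2\pmod3.$$

Since $2$ is not a square modulo $3$, this contradicts $c_8=-3$.

4.4.2. *The number of dimensions.* Let $N$ be large, and choose a power $Q$ of $2$ with

$$(\log N)^{1+\varepsilon}\le Q<2(\log N)^{1+\varepsilon}.$$

Consider the primes $m\le N/2$ with $m\equiv Q+1\pmod{2Q}$. By Lemma 4.1(i), their number is asymptotic to $N/(2Q\log N)$. For each of them put $n=2m-1$. Then $Q$ is the largest power of $2$ dividing $M=m-1$, as in Section 4.2.

Discard $m$ if $n$ has a positive divisor $q\ne1,n$ with $q\equiv\pm1\pmod Q$. The divisor $n/q$ has the same property, so we may assume $Q-1\le q\le\sqrt N$.

For a given odd $q$, the primes concerned lie in one reduced residue class modulo $2Qq$. By Lemma 4.1(ii) there are $O\big(N/(Q\varphi(q)\log N)\big)$ of them. Since $q/\varphi(q)=O(\log\log N)$,

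$$\sum_{\substack{Q-1\le q\le\sqrt N\\ q\equiv\pm1\ (\mathrm{mod}\ Q)}}\frac1{\varphi(q)}=O\Big(\frac{\log N\,\log\log N}Q\Big)=o(1).$$

So only $o(N/(Q\log N))$ primes are discarded, and at least $CN/(\log N)^{2+\varepsilon}$ remain.

Let $m$ be one of the remaining primes, and suppose that $d$ is exceptional for $n$. Then $d=\pm qm^i$, where $q$ is a positive divisor of $n$ and $0\le i\le2$. Since $d\equiv m\equiv1\pmod Q$, we have $q\equiv\pm1\pmod Q$, and so $q\in\{1,n\}$.

Both values are congruent to $1$ modulo $Q$, and $Q\geq 4$, so $d$ is positive. Now $d<m$ forces $d=1$, which is not exceptional. Proposition 4.1 completes the proof. Q.E.D.

**4.5. Proof of Theorem 4.2.** Here $0<c_1\le n+1$. By (2.6) it suffices to show that $c_1=n+1$.

4.5.1. *The cases $n\neq7$.* Let $n=3\cdot2^k+1$ with $k\ge2$. The modulus $2^{k+2}$ in Theorem 3.1(ii) exceeds $n+1$, so $c_1=n+1$.

Let $n=2^k+2$ with $k\ge4$. By Theorem 3.1(iii), $c_1=2^k\pm3$. Suppose $c_1=2^k-3=n-5$. By (2.5), $n-5$ divides $n(n+1)^2$, hence it divides $5\cdot6^2=180$. But none of $13,29,61,125$ divides $180$, and the other values of $2^k-3$ are too large. So $c_1=2^k+3=n+1$.

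4.5.2. *Dimension seven.* By Theorem 3.1(i) we only have to exclude $c_1=4$. In that case $c_6=56$ by (2.5).

Since $\omega=x^2/a(x)^2$, Lemma 3.1 and the Riemann-Roch theorem give

$$\chi(X,L^k)=\int_Xe^{(k+2)x}a(x)^8\Psi(\omega)=\binom{k+5}7+u\binom{k+4}5+v\binom{k+3}3+w(k+2).$$

By Kodaira vanishing, $\chi(X,L^{-1})=0$, $\chi(X,\mathcal O_X)=1$ and $\chi(X,L)=h^0(X,L)$. Hence $w=0$, $v=1$ and $h^0(X,L)=u+4$. By (2.7),

$$-4\le u\le4.$$

Write the Pontryagin classes of $X$ as $p_ix^{2i}$. From (3.3) and Newton's identities,

$$\begin{aligned}
p_1&=8-24u,\\
p_2&=-1412-312u+1008u^2,\\
p_3&=-21544+93240u+15984u^2-39744u^3.
\end{aligned}$$

On the other hand,

$$p_1=c_1^2-2c_2,\qquad p_2=c_2^2-2c_1c_3+2c_4,\qquad p_3=c_3^2-2c_2c_4+2c_1c_5-2c_6.$$

Put $c_3=4t$ with $t\in\mathbf Q$. Solving these three relations, we obtain

$$\begin{aligned}
c_2&=4+12u,\\
c_4&=-714-204u+432u^2+16t,\\
c_5&=-3393+9309u+1818u^2-3672u^3+16(1+3u)t-2t^2.
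\end{aligned}$$

Substitution in (2.8) gives $E_2t^2-2E_1t+E_0=0$, where

$$\begin{aligned}
E_2&=62+18u,\\
E_1&=1095+834u-432u^2,\\
E_0&=22827-9738u-87435u^2-6210u^3+33048u^4.
\end{aligned}$$

Since $t$ is rational, $D=E_1^2-E_0E_2$ must be a perfect square. For $u=-2,0,2,3,4$ one finds $D<0$. The other four values are as follows.

| $u$ | $D$ | Why $D$ is not a square |
|---|---|---|
| $-4$ | $158982879$ | $D\equiv3\pmod4$ |
| $-3$ | $11159553$ | $D\equiv3\pmod5$ |
| $-1$ | $716169$ | $846^2<D<847^2$ |
| $1$ | $6041649$ | $2457^2<D<2458^2$ |

So $c_1\ne4$. Hence $c_1=8$ and $X\cong\mathbf{C}P^7$. Q.E.D.
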